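\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\HH{\mathbb H}
\def\BB{\mathbb B}
\def\pd{\partial}
\def\sm{\setminus}
\def\ep{\epsilon}
\def\Hess{\mathop{\rm Hess}}
\begin{document}
\title{On conformally flat connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Taubes proved that any closed oriented 4-manifold becomes anti-self-dual after connected sum with enough copies of $\overline{\mathbb{CP}}{}^2$. For conformally flat metrics, Kapovich proved that for each closed spin 4-manifold $M$ there is some $N$, depending on $M$, with $M\# N$ conformally flat.

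We prove that in every dimension $n\ge 3$ there is a {\it single\/} closed manifold $X_n$ such that $M\# kX_n$ is conformally flat for all large $k$, whenever the closed $n$-manifold $M$ is stably parallelizable, or more generally has a formal flat conformal structure. We deduce that every compact domain in a conformally flat manifold embeds conformally in a closed one, and that $M$ is a connected summand of a closed conformally flat manifold if and only if $M$ minus a point is conformally flat.

The main tool is a fibre product over a union of orthants, formed using a map which respects corners and is built from an arithmetic hyperbolic lattice.
\end{abstract}

\section{Introduction}
\label{s1}

A Riemannian manifold is {\it conformally flat\/} if it is locally conformal to Euclidean space. On open manifolds the existence of such metrics is a problem in homotopy theory, by work of Gromov \cite{Grom} and Phillips \cite{Phil}. On closed manifolds it is not. Kuiper \cite{Kuip} showed that the sphere is the only closed simply-connected example, and Goldman \cite{Gold} found closed orientable 3-manifolds with no conformally flat metric, although these are parallelizable.

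One can ask whether such obstructions survive connected sums. The model is the theorem of Taubes \cite{Taub}, that for any closed oriented 4-manifold $M$ the sum $M\# k\overline{\mathbb{CP}}{}^2$ has an anti-self-dual metric for large $k$. Motivated by this, Kapovich \cite{Kapo} proved that every closed spin 4-manifold is a connected summand of a closed conformally flat manifold, and Hwang \cite{Hwan} proved the analogue for orientable 3-manifolds. This leaves two problems, which as far as we know have remained open. Which manifolds are connected summands of closed conformally flat manifolds in dimensions $n\ge 5$? And can the other summand be made from copies of one fixed manifold, as in Taubes' theorem?

We solve both. For each $n\ge 3$ we construct a closed conformally flat $n$-manifold $X_n$ such that if $M$ is closed and satisfies the bundle-theoretic condition necessary for a conformally flat metric, then $M\# kX_n$ is conformally flat for all large $k$ (Theorem \ref{main}). The conformal structure may be prescribed on a compact domain in $M$. It follows that every compact domain in a conformally flat manifold, whatever its holonomy, embeds conformally in a closed conformally flat manifold (Corollary \ref{embed}). It also follows that the connected summands of closed conformally flat manifolds are exactly the $M$ for which $M\sm\{\rm point\}$ is conformally flat (Corollary \ref{summand}). Remarks \ref{rem3} and \ref{rem4} compare our methods and results with those of other authors.

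The central difficulty is to close up a compact manifold $Y$ immersed in $S^n$ in codimension zero. Our approach has a parallel in Joyce's theory of manifolds with corners \cite{Joyc}. The idea there is that a map should pull boundary defining functions back to boundary defining functions, since it then respects corners, and fibre products can be understood stratum by stratum. We encode $Y$ as a domain $D$ spread over $\R^m$, regarded as a union of orthants, and pull $D$ back along such a map from hyperbolic space $\HH^{n+1}$ to $\R^m$. The fibre product is an incomplete hyperbolic manifold with totally geodesic frontier strata. A smoothed level set of the distance to the frontier is locally convex, and compact modulo a lattice. Its Gauss map then gives a closed conformally flat manifold containing $Y$.

Section \ref{s2} defines M\"obius structures and their formal counterparts, and \S\ref{s3} constructs the fibre products. The main results are stated in \S\ref{s4}, with corollaries and examples. Theorems \ref{imm} and \ref{main} are proved in \S\ref{s5} and \S\ref{s6}.

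\section{M\"obius structures, and formal M\"obius structures}
\label{s2}

Throughout, $n\ge 3$, manifolds are smooth, and $B(x,r)$ is an open metric ball. We regard $S^n$ both as the unit sphere in $\R^{n+1}$ and as $\R^n\cup\{\infty\}$. M\"obius transformations may reverse orientation. We write $kX$ for the connected sum of $k$ copies of $X$.

\begin{dfn} A {\it M\"obius structure\/} on an $n$-manifold is a maximal atlas of smooth charts with values in $S^n$ whose transition maps are locally M\"obius transformations. By Liouville's theorem this is the same thing as a conformal class of conformally flat metrics. A local diffeomorphism to $S^n$ {\it induces\/} a M\"obius structure. On a simply-connected manifold every M\"obius structure is induced by such a map, its {\it developing map}.
\end{dfn}

A connected sum of M\"obius manifolds, with either choice of orientations, has a M\"obius structure agreeing with the given ones outside two arbitrarily small balls. One removes round balls and glues by a M\"obius transformation, as in Kulkarni \cite{Kulk}.

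\begin{dfn} A {\it flat bundle\/} $P\to M$ will mean an $S^n$-bundle with locally constant M\"obius transition functions. It has a horizontal foliation $\mathcal F$, whose normal bundle is the vertical tangent bundle $T^vP$.

A {\it formal M\"obius structure\/} on an $n$-manifold $M$ is a triple $(P,s,\Phi)$, where $P$ is a flat bundle, $s$ is a section, and $\Phi:TM\to s^*T^vP$ is an isomorphism. It is {\it integrable\/} on an open set $U$ if $\Phi$ is the vertical part of ${\rm d}s$ on $U$. Writing $s$ in flat trivializations then gives a M\"obius structure on $U$. Every M\"obius structure arises in this way, taking its transition maps as those of $P$.

Reducing the structure group to the maximal compact subgroup ${\rm O}(n+1)$ makes $P$ the unit sphere bundle of a rank $n+1$ vector bundle, written $E_P$.
\end{dfn}

\begin{lem} {\bf(a)} A flat bundle $P\to M$ is part of a formal M\"obius structure if and only if $TM\oplus\R\cong E_P$.

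\noindent{\bf(b)} The rational Pontryagin classes of $E_P$ vanish.

\noindent{\bf(c)} Stably parallelizable manifolds have formal M\"obius structures. For simply-connected manifolds the converse holds.
\label{formal}
\end{lem}

\begin{proof} Given $(s,\Phi)$, the map $(v,a)\mapsto\Phi(v)+as$ is an isomorphism $TM\oplus\R\to E_P$. Given an isomorphism $\Theta$, let $s$ be the unit vector in the direction $\Theta(0,1)$, and $\Phi$ the projection of $\Theta|_{TM}$ to $s^\perp$. This proves (a). Part (b) is Chern--Weil theory, as $E_P\oplus\R$ is the flat vector bundle with fibre $\R^{n+1,1}$ associated to $P$. Part (c) is (a) for the trivial flat bundle.
\end{proof}

We will use the following case of the h-principle for open manifolds, from Gromov \cite{Grom} and Phillips \cite{Phil}. Part (b) goes back to Smale and Hirsch. See \cite[\S 7.2]{ElMi2} for the relative form.

\begin{thm} Let $V$ be an $n$-manifold without boundary, and $Y\subset V$ a compact $n$-dimensional submanifold, possibly empty, such that no component of $V\sm Y$ has compact closure.

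\noindent{\bf(a)} Let $\mathcal F$ be a codimension $n$ foliation of a manifold $P$, with normal bundle $\nu\mathcal F$. Suppose a bundle map $TV\to\nu\mathcal F$ is a fibrewise isomorphism, and near $Y$ is the normal derivative of its base map. Then it is homotopic, through fibrewise isomorphisms fixed near $Y$, to the normal derivative of a map $V\to P$ transverse to $\mathcal F$.

\noindent{\bf(b)} If the derivatives of two local diffeomorphisms $V\to S^n$ are homotopic through fibrewise isomorphisms, then the two maps are smoothly homotopic through local diffeomorphisms.
\label{hprin}
\end{thm}

\section{Walls, corners and fibre products}
\label{s3}

In this section $\Omega$ is an $n$-manifold without boundary, $\iota:\Omega\to S^n$ is a local diffeomorphism, and $K\subseteq\Omega$ is compact. Give $\Omega$ the pullback of the round metric. Fix $\ep\in(0,1)$ such that $\iota$ maps $B(y,2\ep)$ diffeomorphically onto $B(\iota(y),2\ep)$ for all $y\in K$. Then
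\begin{equation}
d(\iota(y),\iota(y'))=d(y,y')\quad\text{if $y\in K$ and $d(y,y')<2\ep$.}
\label{radial}
\end{equation}
Choose $e_1,\ldots,e_m\in\Z^{n+1}$ in general position such that
\begin{equation}
\text{if $u,u'\in S^n$ and $d(u,u')\ge\ep$, then $(e_i\cdot u)(e_i\cdot u')<0$ for some $i$.}
\label{sep}
\end{equation}
This is possible as the set of such pairs $(u,u')$ is compact, the inequality is an open condition, and rational directions are dense. We first transfer $K$ from $S^n$ to $\R^m$.

\begin{dfn} For $y\in K$ define an open subset of $\R^m$ by
\[
O_y=\bigl\{x\in\R^m:\text{$x_i\,(e_i\cdot\iota(y))>0$ for all $i$ with $e_i\cdot\iota(y)\ne0$}\bigr\}.
\]
On $\coprod_{y\in K}\{y\}\times O_y$, with the disjoint union topology, write $(y,x)\sim(y',x')$ if $x=x'$ and $d(y,y')<\ep$. Let $D$ be the quotient, $\pi:D\to\R^m$ the map $[y,x]\mapsto x$, and $D_y$ the image of $\{y\}\times O_y$.
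\end{dfn}

\begin{lem} The relation $\sim$ is an equivalence relation, $D$ is a Hausdorff $m$-manifold, and $\pi$ is a local diffeomorphism with finite fibres, mapping each $D_y$ diffeomorphically to $O_y$. Also $0\notin\pi(D)$.
\label{Dlem}
\end{lem}

\begin{proof} Let $(y,x)\sim(y',x)\sim(y'',x)$. As $x\in O_y\cap O_{y''}$, (\ref{sep}) gives $d(\iota(y),\iota(y''))<\ep$. As $d(y,y'')<2\ep$, (\ref{radial}) gives $d(y,y'')<\ep$. So $\sim$ is transitive.

Two sets $D_y,D_{y'}$ are glued over the whole of $O_y\cap O_{y'}$ if $d(y,y')<\ep$, and are disjoint otherwise. Hence each $D_y$ is open and maps homeomorphically to $O_y$, and distinct points of a fibre have disjoint neighbourhoods. There are finitely many sets $O_y$, and $K$ is compact, so there are finitely many sets $D_y$. Finally, (\ref{sep}) with $u'=-u$ shows that some $e_i\cdot\iota(y)$ is nonzero, so $0\notin O_y$.
\end{proof}

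Next we construct a map to $\R^m$. On $\R\oplus\R^{n+1}$ use the form
\[
\langle v,w\rangle=-\sqrt2\,v_0w_0+v_1w_1+\cdots+v_{n+1}w_{n+1},
\]
and let $\HH=\{v:\langle v,v\rangle=-1,\ v_0>0\}$ be hyperbolic $(n+1)$-space. Let $o\in\HH$ be the point on the $v_0$-axis, so that $T_o\HH=\R^{n+1}$. Rays from $o$ identify the ideal boundary of $\HH$ with $S^n$, on which isometries act by M\"obius transformations. Each $H_i=\HH\cap e_i^\perp$ is a hyperplane through $o$.

\begin{prop} For each $R>1$ there exist a torsion-free cocompact discrete group $\Gamma$ of orientation-preserving isometries of $\HH$, and a smooth $\Gamma$-invariant map $f=(f_1,\ldots,f_m):\HH\to\R^m$, such that:
\begin{itemize}
\item[{\bf(a)}] Each $f_i^{-1}(0)$ is a locally finite disjoint union of hyperplanes, on which ${\rm d}f_i\ne0$. We call these hyperplanes {\rm walls}.
\item[{\bf(b)}] The walls meeting any given ball of radius $R$ have a common point in $\HH$.
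\item[{\bf(c)}] The walls meeting $B(o,R)$ are $H_1,\ldots,H_m$, and $f_i(\exp_o(tu))$ has the same sign as $e_i\cdot u$ for $u\in S^n$ and $0<t<R$.
\item[{\bf(d)}] $B(o,R)$ maps injectively to $\HH/\Gamma$.
\end{itemize}
\label{walls}
\end{prop}

\begin{proof} The isometries of $\HH$ with matrix entries in $\Z[\sqrt2]$ form a cocompact discrete group $\Lambda$, see Borel \cite{Bore}. For an integer $\ell\ge3$, the subgroup $\Lambda(\ell)$ of matrices congruent to $1$ modulo $\ell$ has finite index, preserves orientation, and is torsion-free by Minkowski's lemma. The Galois conjugate of $\langle\,,\,\rangle$ is positive definite. In particular, no nonzero vector with entries in $\Q(\sqrt2)$ is null.

Suppose $\gamma,\gamma'\in\Lambda(\ell)$, and $\gamma H_i,\gamma'H_j$ meet a common ball of radius $R$. Then $|\langle\gamma e_i,\gamma'e_j\rangle|\le|e_i||e_j|\cosh 2R$. The conjugate of $\langle\gamma e_i,\gamma'e_j\rangle$ has modulus at most $|e_i||e_j|$, by Cauchy--Schwarz. So $\langle\gamma e_i,\gamma'e_j\rangle-e_i\cdot e_j$ lies in $\ell\,\Z[\sqrt2]$, and has field norm bounded independently of $\ell$. For large $\ell$ this forces
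\begin{equation}
\langle\gamma e_i,\gamma'e_j\rangle=e_i\cdot e_j.
\label{gram}
\end{equation}
If $i=j$ then $\gamma e_i-\gamma'e_i$ is null, and so zero. Thus a ball of radius $R$ meets at most one translate of each $H_i$. By (\ref{gram}), the form is positive semidefinite on the span of the normals $\gamma e_i$ of all translates meeting this ball. The span, and hence its radical, is defined over $\Q(\sqrt2)$, so the radical is zero. Therefore the span is positive definite, and its orthogonal complement meets $\HH$. This gives (b).

For fixed $i$ the translates of $H_i$ are disjoint, so their complementary regions can be given signs which alternate across each translate. There are two ways to do so, and we take the one agreeing with the sign of $\langle\,\cdot\,,e_i\rangle$ on $B(o,R)$. With these signs set $f_i=\pm\psi(d(\,\cdot\,,\Lambda(\ell)H_i))$, where $\psi$ is smooth and nondecreasing, $\psi(t)=t$ near $0$, and $\psi$ is constant on $[\frac12,\infty)$. Let $\Gamma\subseteq\Lambda(\ell)$ be the subgroup of index at most $2^m$ preserving all the signs. Then (a) and (c) hold. Only finitely many elements of $\Lambda$ move $o$ by less than $2R$, so (d) holds for large $\ell$.
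\end{proof}

\begin{dfn} As $\pi$ is a local diffeomorphism, $f$ and $\pi$ are transverse. Form the fibre product
\[
W=\HH\times_{f,\R^m,\pi}D=\bigl\{(w,\xi)\in\HH\times D:f(w)=\pi(\xi)\bigr\}.
\]
The projection $p:W\to\HH$ is a local diffeomorphism with finite fibres, which makes $W$ an incomplete hyperbolic manifold. The group $\Gamma$ acts freely and properly on $W$ through the first factor.

By a {\it section\/} we mean a continuous section of $p$ over an open subset of $\HH$. Since $W$ is Hausdorff, two sections over a connected set which agree at one point are equal. A section $\sigma$ over an open ball $B$ {\it extends across\/} $z\in\pd B$ if some section over a ball $B'$ centred at $z$ agrees with $\sigma$ on $B\cap B'$.

For $z\in\HH$ let $L(z)$ be the intersection of all walls through $z$, with $L(z)=\HH$ if there are none. It is a complete totally geodesic subspace.
\end{dfn}

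\begin{prop} {\bf(a)} We have $o\notin p(W)$.

\noindent{\bf(b)} Let $\sigma$ be a section over an open ball $B$, and $z\in\pd B$. If $L(z)$ meets $B$, then $\sigma$ extends across $z$.

\noindent{\bf(c)} There is an injective local diffeomorphism $c:K^\circ\times(0,R)\to W$ with $p\circ c(y,t)=\exp_o(t\,\iota(y))$.
\label{fibre}
\end{prop}

\begin{proof} Part (a) holds as $f(o)=0\notin\pi(D)$.

For (b), let $B'$ be a ball centred at $z$ meeting only walls through $z$. By convexity there is $z'\in L(z)\cap B\cap B'$. Write $\sigma(z')=(z',[y,f(z')])$. Every wall meeting $B'$ contains $z'$. So if $f_i(z')\ne0$, then $f_i$ has constant sign on $B'$. Hence $f(B')\subseteq O_y$, and $w\mapsto(w,[y,f(w)])$ is a section over $B'$. It agrees with $\sigma$ at $z'$, and so on the convex set $B\cap B'$.

For (c), put $w=\exp_o(t\,\iota(y))$. Then $f(w)\in O_y$ by Proposition \ref{walls}(c), and we define $c(y,t)=(w,[y,f(w)])$. For $(y',t')$ near $(y,t)$ the second component of $c(y',t')$ lies in $D_y$, so $c$ is a local diffeomorphism. If $c(y,t)=c(y',t')$ then $t=t'$, $\iota(y)=\iota(y')$ and $d(y,y')<\ep$, so $y=y'$ by (\ref{radial}).
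\end{proof}

\begin{rem} Here are parallels and precedents for this construction. By (\ref{gram}) and general position, the walls cross normally away from a discrete set. Off this set the preimage under $f$ of each closed orthant is a manifold with corners, and $f$ pulls the boundary defining functions $\pm x_i$ back to boundary defining functions. So $f$ is smooth there in the sense of Joyce \cite[Def.~3.1]{Joyc}, and $L(z)$ agrees near $z$ with the corner stratum through $z$. Proposition \ref{fibre}(b) resembles the principle of \cite[\S 4, \S 6]{Joyc}, that fibre products along such maps can be read off from the corners. As $\pi$ is a local diffeomorphism, the existence of our fibre product is elementary.

Separating totally geodesic hypersurfaces by congruence conditions goes back to Millson \cite{Mill}. Fibre products with hyperbolic manifolds with corners underlie the strict hyperbolization of Charney and Davis \cite{ChDa}. Ontaneda \cite{Onta} uses pieces with widely separated faces, and Bustamante, Reyes and Riolo \cite{BRR} apply hyperbolization to flat manifolds. Gromov and Thurston \cite{GrTh} use wide collars to put flat conformal structures on certain hyperbolic cone manifolds.
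\label{rem3}
\end{rem}

\section{Conformal embeddings and connected sums}
\label{s4}

Our first theorem closes up immersed domains. It is proved in \S\ref{s5}.

\begin{thm} Let $\Omega$ be an $n$-manifold without boundary, with the M\"obius structure and orientation induced by a local diffeomorphism $\iota:\Omega\to S^n$, and let $Y\subseteq\Omega$ be compact. Then a neighbourhood of $Y$ is isomorphic to an open subset of a closed oriented M\"obius $n$-manifold.
\label{imm}
\end{thm}

From this we will deduce our main result, in \S\ref{s6}.

\begin{thm} For each $n\ge3$ there is a closed, connected, oriented M\"obius $n$-manifold $X_n$ with the following property. Let $M$ be a closed connected $n$-manifold with a formal M\"obius structure. Then $M\# kX_n$ has a M\"obius structure for all sufficiently large $k$.

If the formal structure is integrable near a compact $n$-dimensional submanifold $Y\ne M$, then the sums may be taken away from $Y$, and the M\"obius structure may be chosen to agree with the given one on $Y$.
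\label{main}
\end{thm}

\begin{cor} Let $\Omega$ be any M\"obius $n$-manifold without boundary, and $Y\subset\Omega$ a compact connected $n$-dimensional submanifold with $\pd Y\ne\emptyset$. Write $DY$ for its double. Then for all large $k$, the M\"obius structure of $Y$ extends to $DY\# kX_n$.
\label{embed}
\end{cor}

\begin{proof} Let $Y^+\subset\Omega$ be $Y$ with a collar added, and let $M\subset\Omega\times\R$ be the boundary of $Y^+\times[-1,1]$, with corners rounded away from $Y\times\R$. Then $M\cong DY$. Pull the flat bundle $P$ of $\Omega$ back to $M$. The outward normal gives an isomorphism of $TM\oplus\R$ with the pullback of $T\Omega\oplus\R\cong E_P$. The proof of Lemma \ref{formal}(a) turns this into a formal M\"obius structure on $M$, which near $Y\times\{1\}$ is the given integrable one. Apply Theorem \ref{main}.
\end{proof}

Recall that $M$ is {\it almost parallelizable\/} if $M\sm\{\rm point\}$ is parallelizable.

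\begin{cor} A closed connected $n$-manifold $M$ is a connected summand of a closed conformally flat manifold if and only if $M\sm\{\rm point\}$ has a conformally flat metric. This holds if $M$ is almost parallelizable. For simply-connected $M$ it holds only in that case.
\label{summand}
\end{cor}

\begin{proof} Any $M\# N$ contains an open copy of $M\sm\{\rm point\}$. Conversely, apply Corollary \ref{embed} with $Y$ the complement of an open ball in $M$, to get a M\"obius structure on $M\#\overline M\# kX_n$. If $M\sm\{\rm point\}$ is parallelizable then it immerses in $\R^n$, by Theorem \ref{hprin}(a) for the foliation of $\R^n$ by points. If it is simply-connected and conformally flat then it immerses in $S^n$. It is then stably parallelizable, and so parallelizable, being open.
\end{proof}

The hypothesis of Theorem \ref{main} is necessary in the following cases, for any choice of $X_n$.

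\begin{prop} Let $M,N$ be closed connected $n$-manifolds, with $N$ oriented, and suppose $N$ and $M\# N$ have M\"obius structures. If $n\not\equiv1,2\bmod 8$, or if $M$ is simply-connected, then $M$ has a formal M\"obius structure.
\label{converse}
\end{prop}

\begin{proof} The flat bundle of $M\# N$ is trivial over the neck, which is simply-connected. So it yields flat bundles $P\to M$ and $P'\to N$, with isomorphisms $TM\oplus\R\cong E_P$ and $TN\oplus\R\cong E_{P'}$ outside two balls. The obstructions to extending these over the balls lie in $\pi_{n-1}({\rm SO}(n+1))=\pi_{n-1}({\rm SO})$. One vanishes if and only if the other does, since the balls and the neck form $S^n$, and $TS^n\oplus\R$ is trivial.

We use the facts on $\pi_{n-1}({\rm SO})$ collected in \cite[proof of Th.~3.1]{KeMi}. The group is zero if $n\equiv3,5,6,7\bmod8$. If $4\mid n$ it is $\Z$, and a nonzero obstruction would make the rational Pontryagin classes of $TN$ and $E_{P'}$ differ. But these all vanish, by Lemma \ref{formal}. If $n\equiv1,2\bmod 8$ and $M$ is simply-connected, then $E_P$ is trivial, so the obstruction for $M$ lies in the kernel of the $J$-homomorphism. This kernel is zero in these dimensions.
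\end{proof}

\begin{ex} {\bf(a)} For closed simply-connected $M$, the sum $M\# kX_n$ is conformally flat for large $k$ if and only if $M$ is stably parallelizable. This includes all exotic spheres, and all $S^a\times S^b$ with $a,b\ge2$, none of which is conformally flat \cite{Kuip}.

\noindent{\bf(b)} Theorem \ref{main} applies to every closed orientable 3-manifold, including those of \cite{Gold}, and to every closed spin 4-manifold of signature zero.

\noindent{\bf(c)} Let $n\ge4$, and let $G$ be a finitely presented group. Embed a finite 2-complex with fundamental group $G$ in $\R^{n+1}$. The boundary of a smooth regular neighbourhood is stably parallelizable, with fundamental group $G$. So for large $k$, the free product of $G$ with $k$ copies of the fixed group $\pi_1(X_n)$ is the fundamental group of a closed conformally flat $n$-manifold.
\end{ex}

\begin{rem} The almost parallelizable case of Corollary \ref{summand} is due to Hwang \cite{Hwan} for $n=3$, and to Kapovich \cite{Kapo} for $n=4$. Kapovich also starts from an immersion of a punctured manifold, and closes it up using a M\"obius reflection orbifold. This requires configurations of round spheres meeting at integer submultiples of $\pi$, and the complementary summand depends on $M$. Our walls need satisfy no such condition on angles, which is why the construction works for all $n$. To our knowledge Theorem \ref{main} and Corollary \ref{embed} are new even for $n=3,4$.

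In contrast to \cite{Taub}, the summand $X_n$ cannot be simply-connected, by Kuiper's theorem. Our proof does not identify $X_n$ explicitly, or bound $k$.
\label{rem4}
\end{rem}

\section{Proof of Theorem \ref{imm}}
\label{s5}

Write $Y_a$ for the open $a$-neighbourhood of $Y$ in $\Omega$. Choose $\ep$ so small that $K=\overline{Y_{4\ep}}$ is compact, and $K,\ep$ are as at the start of \S\ref{s3}. Fix $e_1,\ldots,e_m$ and $D$. Let $r$ be large, in a way depending only on $n$ and $\ep$, and construct $\Gamma,f,W$ with $R=3r$.

For $x\in W$ let $\rho(x)$ be the supremum of the radii of balls centred at $p(x)$ which carry a section through $x$. By uniqueness these sections combine into a section $\sigma_x$ over $B_x=B(p(x),\rho(x))$. Proposition \ref{fibre}(a) gives $0<\rho(x)\le d(p(x),o)$. Call $z\in\pd B_x$ a {\it contact point\/} of $x$ if $\sigma_x$ does not extend across $z$.

\begin{lem} {\bf(a)} The function $\rho$ is $\Gamma$-invariant and continuous, and we have $|\rho(\sigma_x(w))-\rho(x)|\le d(w,p(x))$ whenever $d(w,p(x))<\frac12\rho(x)$.

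\noindent{\bf(b)} The quotient $\{x\in W:\rho(x)\ge1\}/\Gamma$ is compact.

\noindent{\bf(c)} Every $x$ has a contact point, and $L(z)\cap B_x=\emptyset$ for each contact point $z$.
\label{rho}
\end{lem}

\begin{proof} For (a), invariance is clear. Put $x'=\sigma_x(w)$. Restricting $\sigma_x$ gives $\rho(x')\ge\rho(x)-d(w,p(x))$. Then $p(x)\in B_{x'}$ and $x=\sigma_{x'}(p(x))$, so we may exchange $x$ and $x'$.

For (b), let $\rho(x_j)\ge1$. After translating by $\Gamma$ and taking a subsequence, $p(x_j)\to w$. As $p^{-1}(w)$ is finite, we may suppose that $\sigma_{x_j}(w)=x$ is independent of $j$. Then $x_j=\sigma_x(p(x_j))$ for large $j$, so $x_j\to x$.

For (c), suppose $\sigma_x$ extends across every point of $\pd B_x$. If two balls with centres on $\pd B_x$ meet, then their intersection is convex and meets $B_x$. So the extensions agree on overlaps, and give a section over a larger ball, a contradiction. The last claim is Proposition \ref{fibre}(b).
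\end{proof}

We use three elementary facts about $\HH$. First, a totally geodesic subspace or half-space at distance at least $t$ from a point $v$ subtends at $v$ an angle which tends to zero as $t\to\infty$. Second, if $d(v,z)\ge t$, then on $B(v,2)$ the function $d(\,\cdot\,,z)$ differs from the Busemann function with the same value and gradient at $v$ by an amount tending to zero as $t\to\infty$. Third, a Busemann function $\beta$ has $|{\rm d}\beta|=1$ and $\Hess\beta=g_\HH-{\rm d}\beta\otimes{\rm d}\beta$. Below, $o(1)$ denotes a quantity bounded by a function of $n$ and $r$ alone which tends to zero as $r\to\infty$.

\begin{lem} Let $|\rho(x)-r|\le1$, and let $z$ be a contact point of $x$. Let $\beta$ be the Busemann function with the same value and gradient as $d(\,\cdot\,,z)$ at $v=p(x)$. Then $\rho\circ\sigma_x-\beta=o(1)$ on $B(v,2)$.
\label{horo}
\end{lem}

\begin{proof} Let $w\in B(v,2)$, and let $z'$ be a contact point of $x'=\sigma_x(w)$. The sections $\sigma_x,\sigma_{x'}$ agree on the convex set $B_x\cap B_{x'}$. Hence $z\notin B_{x'}$ and $z'\notin B_x$, that is, $\rho(x')\le d(w,z)$ and $\rho(x)\le d(v,z')$. As $\rho(x)=d(v,z)$ and $\rho(x')=d(w,z')$, we obtain
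\begin{equation}
d(w,z')-d(v,z')\le\rho(x')-\rho(x)\le d(w,z)-d(v,z).
\label{squeeze}
\end{equation}
By Lemma \ref{rho}(a),(c), both $L(z)$ and $L(z')$ miss $B(v,r-5)$, so each subtends an angle $o(1)$ at $v$. Also $z,z'\in B(v,r+6)\subseteq B(v,R)$, so $L(z)\cap L(z')\ne\emptyset$ by Proposition \ref{walls}(b). Therefore the angle at $v$ between $z$ and $z'$ is $o(1)$. By the second fact, both outer terms in (\ref{squeeze}) are $\beta(w)-\beta(v)+o(1)$. Since $\beta(v)=\rho(x)$, the lemma follows.
\end{proof}

Fix a smooth kernel $\kappa(v,w)\ge0$ on $\HH\times\HH$ which depends only on $d(v,w)$, vanishes for $d(v,w)\ge1$, and has integral $1$ in $w$. On $\{\rho>3\}$ define
\[
\phi(x)=\int_{B(p(x),1)}\kappa(p(x),w)\,\rho(\sigma_x(w))\,{\rm d}w,
\]
and put $\tilde N=\phi^{-1}(r)$. The map $G$ in the next proposition is the hyperbolic Gauss map, as in Epstein \cite{Epst}.

\begin{prop} For large $r$, $\tilde N$ is a smooth hypersurface in $W$ with unit normal $\nu=\nabla\phi/|\nabla\phi|$. Let $G(x)\in S^n$ be the endpoint of the ray from $p(x)$ in the direction ${\rm d}p(\nu)$. Then $G:\tilde N\to S^n$ is a $\Gamma$-equivariant local diffeomorphism, and makes $N=\tilde N/\Gamma$ into a closed oriented M\"obius manifold.
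\label{closed}
\end{prop}

\begin{proof} Near $p(x)$ the function $\phi\circ\sigma_x$ is the convolution $\kappa*(\rho\circ\sigma_x)$, so $\phi$ is smooth. It is $\Gamma$-invariant, and $|\phi-\rho|\le1$. Thus $\tilde N$ is a closed subset of $\{|\rho-r|\le1\}$, and $N$ is compact by Lemma \ref{rho}(b).

Let $x\in\tilde N$, and take $\beta$ from Lemma \ref{horo}. The isometries fixing the ideal centre of $\beta$ act transitively on $\HH$, commute with convolution, and change $\beta$ by constants. So $\kappa*\beta-\beta$ is constant. Differentiating the kernel in $\kappa*(\rho\circ\sigma_x-\beta)$ now shows that at $x$ we have
\begin{equation}
{\rm d}\phi={\rm d}\beta+o(1),\qquad\Hess\phi=g_\HH-{\rm d}\beta\otimes{\rm d}\beta+o(1).
\label{hess}
\end{equation}
Hence $\tilde N$ is a smooth hypersurface, and its shape operator $\xi\mapsto\nabla_\xi\nu$ is close to the identity.

In the hyperboloid model $G(x)$ is the null line through $p(x)+{\rm d}p(\nu)$. The derivative of this null vector along $0\ne\xi\in T_x\tilde N$ is ${\rm d}p(\xi+\nabla_\xi\nu)$. This has positive square, so it is not a multiple of the null vector. Thus $G$ is a local diffeomorphism. It is clearly equivariant, and $\Gamma$ acts on $S^n$ by orientation-preserving M\"obius transformations.
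\end{proof}

The next proposition completes the proof of Theorem \ref{imm}.

\begin{prop} For large $r$ there is an open embedding $Y_\ep\to\tilde N$ whose composition with $G$ is $\iota$, and whose composition with $\tilde N\to N$ is injective.
\end{prop}

\begin{proof} Put $C=-\log\sin\ep$, and let $y\in Y_{3\ep}$ and $r-2\le t\le r+C+2$. For large $r$ we have $2t<R$. Consider the open cone with vertex $o$ over $B(\iota(y),\ep)$. The distance $a$ from $\exp_o(t\,\iota(y))$ to its complement satisfies $\sinh a=\sin\ep\,\sinh t$, so $a\ge t-C$. Proposition \ref{fibre}(c) gives a section through $c(y,t)$ over the part of this cone in $B(o,R)$. Hence
\[
t-C\le\rho(c(y,t))\le t.
\]
So $\phi(c(y,t))$ is defined, is less than $r$ when $t=r-2$, and exceeds $r$ when $t=r+C+2$.

Suppose $x=c(y,t)\in\tilde N$, and let $z$ be a contact point of $x$. Then $d(o,z)\le t+r+1<R$, so $o\in L(z)$ by Proposition \ref{walls}(c). As $L(z)$ misses $B_x$, the angle at $p(x)$ between $z$ and $o$ is $o(1)$. By (\ref{hess}), $\nu$ makes an angle $o(1)$ with $\pd c/\pd t$. Thus $\phi\circ c$ has positive $t$-derivative wherever it equals $r$. It follows that there is a unique $t(y)$ in our interval with $c(y,t(y))\in\tilde N$, and that $t(y)$ is smooth in $y$. So $j(y)=c(y,t(y))$ defines an open embedding $j:Y_{3\ep}\to\tilde N$. It remains injective in $N$, by Proposition \ref{walls}(d).

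The ray defining $G(j(y))$ lies in the half-space at distance $t(y)$ from $o$ in the direction $\iota(y)$. So $d(G(j(y)),\iota(y))<\ep/4$ for large $r$. There is therefore a local diffeomorphism $g:Y_{3\ep}\to\Omega$ with $\iota\circ g=G\circ j$ and $d(g(y),y)<\ep/4$.

Let $y_0\in Y_\ep$. All points of $g^{-1}(y_0)$ lie in $B(y_0,\ep)$. On the boundary of this ball, $g$ is homotopic to the inclusion within $B(y_0,2\ep)\sm\{y_0\}$, so the local degrees of $g$ at these points sum to $1$. They all have the same sign, as $g$ is a local diffeomorphism and the ball is connected. So $g^{-1}(y_0)$ is one point. Hence $g^{-1}:Y_\ep\to Y_{3\ep}$ is an open embedding, and $j\circ g^{-1}$ is the required map.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{s6}

Theorem \ref{hprin} gives a M\"obius structure on $M$ outside some balls, which we must fill. We first fill them with no control on topology. Applying this to finitely many model maps defines $X_n$, and we then show that these models suffice. Fix a smooth nondecreasing $\lambda:\R\to[0,1]$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

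\begin{dfn} Let $\BB\subset\R^n$ be a closed round ball, with boundary $\Sigma$. A {\it null collar\/} is a local diffeomorphism $g$ from a neighbourhood of $\Sigma$ to $S^n$ which, near $\Sigma$, is smoothly homotopic to the inclusion through local diffeomorphisms. A closed connected oriented $n$-manifold $N$ {\it fills\/} $g$ if $\BB\# N$ has a M\"obius structure which is induced by $g$ near $\Sigma$.

Fix such a homotopy. Restricting it to $\Sigma$ gives immersions $j_\tau:\Sigma\to S^n$ for $\tau\in[0,1]$, with $j_0=g|_\Sigma$ and $j_1$ the inclusion. Let $\nu_\tau$ be the unit normal corresponding to the direction into $\BB$, and put
\[
g_\tau(s,t)=\exp_{j_\tau(s)}(t\,\nu_\tau(s)).
\]
There is $t_0>0$ such that every $g_\tau$ is a local diffeomorphism on $\Sigma\times(-t_0,t_0)$.

For $0<\delta<t_0$, a {\it $\delta$-return at\/} $\tau$ is a compact oriented M\"obius manifold whose boundary is two copies of $\Sigma$. We require these to have collars identified with $\Sigma\times[\delta,\delta+a)$ and $\Sigma\times(-a,0]$ for some $a>0$, on which the M\"obius structure and orientation are induced by $g_\tau$.
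\end{dfn}

\begin{prop} {\bf(a)} Every null collar is filled by some $N$.

\noindent{\bf(b)} Let $g$ be a null collar, and $\mathcal C$ a class of closed connected oriented manifolds. Suppose that for some $\delta$ and every $\tau$ there is a $\delta$-return at $\tau$ which is diffeomorphic, relative to its boundary, to a connected sum of $\Sigma\times[0,1]$ with members of $\mathcal C$. Then $g$ is filled by a connected sum of members of $\mathcal C$.
\label{fill}
\end{prop}

\begin{proof} Suppose we have a $\delta$-return at each $\tau$. Choose $0=\tau_0<\cdots<\tau_q=1$ so close together that for each $i=1,\ldots,q$ the map
\[
(s,t)\longmapsto g_{\tau_{i-1}+\lambda(t/\delta)(\tau_i-\tau_{i-1})}(s,t)
\]
is a local diffeomorphism on $\Sigma\times[0,\delta]$. This gives $q$ M\"obius cylinders. Glue in order the first cylinder, the return at $\tau_1$, the second cylinder, the return at $\tau_2$, and so on, ending with the return at $\tau_q=1$ and then $\BB$ itself. On both sides of each junction the structure is induced by the same $g_{\tau_i}$, so the result is a compact oriented M\"obius manifold with boundary $\Sigma$.

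Near this boundary the structure is induced by $g_0$, which differs from $g$ by a diffeomorphism of collars fixing $\Sigma$. So the component containing $\Sigma$ has the form $\BB\# N$, where $N$ fills $g$. All gluings use the identity of $\Sigma$, and (b) follows.

For (a) it remains to find $\delta$-returns. By Theorem \ref{imm} with $\iota=g_\tau$, a neighbourhood of $\Sigma\times[0,\delta]$ embeds in a closed oriented M\"obius manifold. The complement of $\Sigma\times(0,\delta)$ in this manifold is a $\delta$-return at $\tau$.
\end{proof}

We now choose the models. They play the part of the wrinkles of Eliashberg and Mishachev \cite{ElMi1}, and the point is that their shapes lie in a precompact family. All choices in the next definition depend only on $n$.

\begin{dfn} Write points of $\R^n$ as $(a,b)\in\R^{n-1}\times\R$, and let $\BB_t$ be the closed ball of radius $t$ about $0$. Fix a smooth radial function $\chi:\R^{n-1}\to[0,1]$, equal to $1$ on $\{|a|\le1\}$ and supported in $\{|a|<2\}$. Put
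\[
l=22^{n-1},\quad T=12l+7,\quad A=T+1,\quad A'=A+Al\bigl(\|\chi\|_{C^2}+1\bigr),
\]
using $C^k$ norms invariant under Euclidean isometries. Let $\mathcal U$ be the set of smooth functions $u$ on $\{|a|\le5\}$ with $\|u\|_{C^2}\le A'$. For $u\in\mathcal U$ define
\[
\Psi_u:\BB_5\longrightarrow\R^n,\qquad\Psi_u(a,b)=\bigl(a,\;b-A\chi(a)\lambda(b)+u(a)\bigr).
\]
These maps have uniformly bounded derivatives, and have Jacobian determinant $1$ outside the box $Q=\{|a|\le2,\ 0\le b\le1\}$, which lies in the interior of $\BB_3$.

Fix a smooth $\theta:\BB_5\to[0,1]$, equal to $0$ on $\BB_4$ and to $1$ near $\pd\BB_5$. Then there is $\eta>0$ such that for all $u\in\mathcal U$ and all smooth $F:\BB_5\to\R^n$,
\begin{equation}
\begin{gathered}
\text{if $\|F-\Psi_u\|_{C^1}<\eta$, then $\theta F+(1-\theta)\Psi_u$}\\
\text{is a local diffeomorphism on $\BB_5\sm Q$.}
\end{gathered}
\label{interp}
\end{equation}
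By the Arzel\`a--Ascoli theorem, there is a finite subset $\mathcal U_0\subset\mathcal U$ such that every element of $\mathcal U$ is within $\eta/2$ of $\mathcal U_0$ in the $C^1$ norm.

Near $\pd\BB_3$ each $\Psi_u$ is a null collar, since the linear homotopy to the inclusion has Jacobian determinant $1$ outside $Q$. For $u\in\mathcal U_0$, use Proposition \ref{fill}(a) to choose $N_u$ filling it. Define $X_n$ to be the connected sum of the $N_u$ for $u\in\mathcal U_0$.
\end{dfn}

\begin{lem} Each $N_u$, and hence $X_n$, has a M\"obius structure.
\label{Nflat}
\end{lem}

\begin{proof} Let $\tilde\lambda$ be smooth and compactly supported, equal to $\lambda$ on $(-\infty,5]$, and nonincreasing on $[1,\infty)$. The map $(a,b)\mapsto(a,b-A\chi(a)\tilde\lambda(b))$ is the identity outside a compact set, so it extends to $S^n$. It is a local diffeomorphism on $S^n\sm Q$, and equals $\Psi_0$ on $\BB_4$.

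The shear $(a,b)\mapsto(a,b+u(a))$ agrees on $\Psi_0(\BB_4)$ with a compactly supported diffeomorphism of $\R^n$, the time one flow of a cutoff of $u(a)\,\pd/\pd b$. Composing the two maps gives a local diffeomorphism $S^n\sm Q\to S^n$ equal to $\Psi_u$ near $\pd\BB_3$. So the M\"obius structure on $\BB_3\# N_u$ extends to $S^n\# N_u\cong N_u$.
\end{proof}

\begin{prop} Every null collar is filled by a connected sum of copies of the $N_u$, for $u\in\mathcal U_0$.
\label{uniform}
\end{prop}

\begin{proof} We construct the returns needed in Proposition \ref{fill}(b). Fix $\tau$, and give $\Sigma$ the metric induced by $j_\tau$. All statements below about small $\delta$ are uniform in $\tau$ and in points of $\Sigma$, as $[0,1]\times\Sigma$ is compact.

Let $\{s_i\}$ be a maximal subset of $\Sigma$ whose points are at least $\delta$ apart. For small $\delta$, comparing volumes shows that fewer than $l$ of them lie within $10\delta$ of any given point. So we can choose colours $c_i\in\{1,\ldots,l\}$ such that distinct points of the same colour are more than $10\delta$ apart. Put $\chi_i(s)=\chi(\delta^{-1}\exp_{s_i}^{-1}(s))$, extended by zero. By maximality $1\le\sum_i\chi_i\le l$. On $\Sigma\times[0,T]$ define
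\[
h(s,t)=1+t-A\sum_i\chi_i(s)\lambda(t-12c_i)+A\Bigl(\sum_i\chi_i(s)-1\Bigr)\lambda(t-T+1).
\]
This is bounded in terms of $n$, so $\delta|h|<t_0$ for small $\delta$. Put
\[
F(s,t)=g_\tau\bigl(s,\delta\,h(s,t)\bigr).
\]
We have $h=1+t$ near $t=0$, and $h=t-T$ near $t=T$. So near the two ends, $F$ induces the collars required of a $\delta$-return.

For each $i$ use oriented coordinates $(a,b)\mapsto(\exp_{s_i}(\delta a),12c_i+b)$ to embed $\BB_5$ in $\Sigma\times(0,T-1)$. These copies of $\BB_5$ are disjoint, by the choice of colours. Outside the corresponding copies of $Q$ we have $\pd h/\pd t\ge1$, so $F$ is a local diffeomorphism there. In the $i^{\rm th}$ copy of $\BB_5$ we have $F=E_i\circ\Psi_{u_i}$, where
\begin{align*}
E_i(a,b)&=g_\tau\bigl(\exp_{s_i}(\delta a),\delta b\bigr),\\
u_i(a)&=1+12c_i-A\sum_{j\,:\,c_j<c_i}\chi_j\bigl(\exp_{s_i}(\delta a)\bigr).
\end{align*}
Fewer than $l$ terms of this sum are not identically zero on $\{|a|\le5\}$. As $\delta\to0$, the transition maps between the rescaled normal coordinates at $s_i$ and $s_j$ approach Euclidean isometries in $C^2$. Thus $u_i\in\mathcal U$ for small $\delta$.

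The derivative of $E_i$ at $0$ is $\delta$ times a linear isometry. Let $\mu_i$ be stereographic projection from the antipode of $E_i(0)$, followed by the linear similarity which makes ${\rm d}(\mu_i\circ E_i)|_0$ the identity. Then $\mu_i$ is a M\"obius transformation, and $\mu_i\circ E_i$ tends to the identity in $C^1$ on compact sets as $\delta\to0$. So for small $\delta$ we have $\|\mu_i\circ F-\Psi_{u_i}\|_{C^1}<\eta/2$. Hence there is $u\in\mathcal U_0$, depending on $i$, with $\|\mu_i\circ F-\Psi_u\|_{C^1}<\eta$.

On the $i^{\rm th}$ copy of $\BB_5$ replace $F$ by
\[
\mu_i^{-1}\circ\bigl(\theta\cdot(\mu_i\circ F)+(1-\theta)\Psi_u\bigr).
\]
By (\ref{interp}), the new map is still a local diffeomorphism outside the copies of $Q$. Near the $i^{\rm th}$ copy of $\pd\BB_3$ it induces the same M\"obius structure as $\Psi_u$. Replacing this copy of $\BB_3$ by $\BB_3\# N_u$, for each $i$, gives a $\delta$-return of the required form.
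\end{proof}

Now let $M,Y$ and $(P,s,\Phi)$ be as in Theorem \ref{main}, allowing $Y=\emptyset$. In each of the finitely many components of $M\sm Y$ choose a coordinate ball $\BB_2$, positively oriented if $M$ is oriented. Let $V$ be $M$ with the centres of these balls removed. By Theorem \ref{hprin}(a), on $V$ the pair $(s,\Phi)$ is homotopic, relative to a neighbourhood of $Y$, to the normal derivative of a map $V\to P$ transverse to $\mathcal F$. Composing this map with the projections to $S^n$ in flat trivializations gives a M\"obius structure on $V$, equal to the given one on $Y$.

In one of the balls, consider the shell $U=\{\frac12<|x|<\frac32\}$. The homotopy gives a map $U\times[0,1]\to P\to M$. The pullback of $P$ along it is a trivial flat bundle, since $U$ is simply-connected. Trivializing it turns our homotopy into a homotopy of fibrewise isomorphisms $TU\to TS^n$. At one end this is the derivative of a developing map $g:U\to S^n$. At the other end it extends over $\BB_2$, because $(s,\Phi)$ does.

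Fibrewise isomorphisms $T\BB_2\to TS^n$ are determined up to homotopy by their effect on orientation. So after composing $g$ with a reflection if necessary, Theorem \ref{hprin}(b) shows that $g$ is a null collar for $\BB_1$.

Fill each of these null collars using Proposition \ref{uniform}. This gives a M\"obius structure on the connected sum of $M$ with $k_u$ copies of $N_u$ for each $u\in\mathcal U_0$, for some integers $k_u\ge0$. If $k\ge\max_uk_u$, we take a further M\"obius connected sum with $k-k_u$ copies of each $N_u$, away from $Y$, as Lemma \ref{Nflat} allows. The result is a M\"obius structure on $M\# kX_n$ which agrees with the given one on $Y$. This proves Theorem \ref{main}.

\end{document}
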